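\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\DeclareMathOperator{\tie}{tie}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\poly}{poly}

\title{Computing exact minimum $k$-partitions of hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized polynomial-time algorithm for Hypergraph $k$-Partition for every fixed $k$.
The problem is to divide the vertices of a weighted hypergraph, with hyperedges of any size, into $k$ nonempty parts so that the sum of the cut values of the parts is minimum.
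Polynomial-time algorithms were previously known for $k\le 5$.

The algorithm applies whenever the charge for a hyperedge is a strictly increasing function of the number of parts it meets.
If the function has a flat step followed by a rise, we show that the problem is NP-hard.
\end{abstract}

\section{Introduction}

We study exact algorithms for partitioning a hypergraph $G=(V,E)$ with positive integer weights $w$ into a fixed number $k$ of parts.
A \emph{$k$-partition} $P=(V_1,\dots,V_k)$ divides $V$ into $k$ nonempty sets.
For $A\subseteq V$, let $\delta(A)$ be the set of hyperedges that meet both $A$ and $V\setminus A$.
The \emph{Hypergraph $k$-Partition} problem asks for a $k$-partition minimizing $\sum_i w(\delta(V_i))$.\footnote{Throughout, $n=|V|\ge k$, $[k]=\{1,\dots,k\}$, and $w(F)$ is the total weight of a set $F$ of hyperedges. We write $|G|$ for the bit length of the input. Parallel hyperedges are allowed. Two sets \emph{meet} if they intersect, and \emph{miss} each other otherwise.}

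More generally, let $|e|_P$ be the number of parts that $e$ meets. Given a \emph{penalty} $g:[k]\to\mathbb Z$, we wish to minimize
\[
\cost_g(P)=\sum_{e\in E} w(e)\,g(|e|_P).
\]
Hypergraph $k$-Partition has $g(1)=0$ and $g(x)=x$ for $x\ge2$.
The \emph{connectivity} objective has $g(x)=x-1$.
\emph{Hypergraph $k$-Cut} has $g(1)=0$ and $g(x)=1$ for $x\ge 2$.
On graphs, all three are the minimum $k$-cut problem.

\subsubsection*{Three known cases}

Suppose first that hyperedges have bounded size, and replace each one by a clique.
For the three objectives above, an optimal partition becomes a constant-factor approximate minimum $k$-cut of a graph, and such cuts can be enumerated \cite{KS96}.

Second, Hypergraph $k$-Cut is solvable in polynomial time for every fixed $k$, even with large hyperedges \cite{CXY21,FPZ19,CC22}.
There the cost is determined by which hyperedges are cut, regardless of how they are cut.

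Third, for very small $k$ one can appeal to algorithms for partitioning submodular functions \cite{OFN12,GQ12,HLMSX23}.
They solve Hypergraph $k$-Partition for $k\le5$, and the connectivity objective for $k\le 4$.

\subsubsection*{The search for a polynomial algorithm}

Whether Hypergraph $k$-Partition is polynomial-time solvable for every fixed $k$ has, to our knowledge, remained open; see \cite{OFN12,CC22,HLMSX23}.
The two main tools for $k$-cut are random contraction and minimum cuts between a few guessed vertices.
A small example shows why neither applies directly.

Take three large disjoint sets $V_1,V_2,V_3$, and the three hyperedges $V_1\cup V_2$, $V_1\cup V_3$ and $V_2\cup V_3$, all with the same huge weight.
Give each vertex a light edge to a different set.
Under the connectivity objective, $(V_1,V_2,V_3)$ is the only optimum.
It cuts every hyperedge, so any contraction of a hyperedge destroys it.
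Also, no $V_i$ is a minimum cut between a proper subset of $V_i$ and the other parts, since dropping a vertex from $V_i$ saves its light edge.

\subsubsection*{Our results}

We resolve the question for randomized algorithms.

\begin{theorem}[Hypergraph $k$-Partition]\label{thm:main}
A randomized algorithm finds, with high probability, an exact optimum for Hypergraph $k$-Partition in time $n^{O(k^{13})}\poly(|G|)$.
\end{theorem}

This is the case $\gamma=k$ of the next theorem.
The connectivity objective is the case $\gamma=k-1$.
The penalty need not give rise to a submodular objective.

\begin{theorem}[Increasing penalties]\label{thm:penalty}
Let $g:[k]\to\mathbb Z$ be strictly increasing, and let $\gamma=g(k)-g(1)$.
A randomized algorithm finds, with high probability, a $k$-partition minimizing $\cost_g$ in time $n^{O(\gamma^5k^8)}\poly(|G|)$.
\end{theorem}

The exponent must grow with $k$ unless $\mathrm{FPT}=\mathrm{W}[1]$, already for graphs \cite{DEFPR03}.
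The word ``strictly'' cannot be dropped.

\begin{theorem}[Flat steps]\label{thm:hard}
Fix $k\ge3$ and a nondecreasing $g:[k]\to\mathbb Z$ with $g(a)=g(a+1)<g(a+2)$ for some $a$.
Then minimizing $\cost_g$ over $k$-partitions is NP-hard.
\end{theorem}

\subsection*{Techniques}

Our approach resembles the method that Rubinstein, Schramm and Weinberg \cite{RSW18} used to find exact minimum cuts with few cut queries.
They use approximate information only to decide what can be contracted safely.
In their $s$-$t$ algorithm, an approximate maximum flow accounts for nearly all of the optimal cut.
Once it is removed, the optimal cut has too little weight left to divide a well-connected set.

We handle a part $V_j$ of an optimal partition in three steps:
(1) find a set $C\subseteq V_j$ that meets nearly all of $\delta(V_j)$;
(2) delete the hyperedges that meet $C$; and
(3) randomly contract the others.
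Deletion in Step (2) does not affect hyperedges that miss $V_j$.
Suppose those hold another part $V_i$ together with connectivity about $\tau$, while the undeleted hyperedges of $\delta(V_j)$ weigh $O(\tau)$.
Then with inverse-polynomial probability, Step (3) shrinks $V_i$ to a few super-vertices and never crosses the boundary of $V_j$.

The difficulty is to find a scale $\tau$ at which both conditions hold, since $\tau$ may be exponentially smaller than the optimum.
We draw an arc from $i$ to $j$ if $V_i$ breaks into many pieces at cost at most $\tau$ when hyperedges meeting $V_j$ are free.
We take the least $\tau$ for which this digraph is strongly connected.
Minimality yields a nontrivial set of parts that no cheaper arc enters, which gives the first condition.
Strong connectivity lets us compare the optimum with partitions built from arborescences, which gives the second.
The set $C$ is then found using minimum cuts and extreme sets.

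\subsection{Related work}

Goldschmidt and Hochbaum \cite{GH94} gave the first polynomial-time algorithm for graph $k$-cut with fixed $k$, by guessing a few vertices on each side of a part.
Karger and Stein \cite{KS96} gave a faster one based on random contraction \cite{Kar93}, whose analysis was made tight in \cite{GHLL22}.
For recent improvements see \cite{LV26,Vau26}.
Both approaches have been extended to Hypergraph $k$-Cut: contraction by Chandrasekaran, Xu and Yu \cite{CXY21} and by Fox, Panigrahi and Zhang \cite{FPZ19}, and guessing by Chandrasekaran and Chekuri \cite{CC22}.
The latter authors also showed how to minimize $\max_i w(\delta(V_i))$ for fixed $k$ \cite{CC23}.

The closest work on our objective concerns minimizing $\sum_i f(V_i)$ for a submodular $f$.
Okumoto, Fukunaga and Nagamochi \cite{OFN12} solved $k=3$.
Gui\~nez and Queyranne \cite{GQ12} solved $k=4$ for symmetric $f$.
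Hirayama, Liu, Makino, Shi and Xu \cite{HLMSX23} solved $k=4$ in general and $k=5$ for symmetric $f$.
For larger $k$ and symmetric $f$, greedy splitting gives a $(2-2/k)$-approximation \cite{ZNI05}.

Several of our ingredients are standard.
Bounding the structure of an optimum by comparing it with partitions into small pieces is the strategy of \cite{GH94,CC22}.
Greedy splitting along light cuts is used in the same way in \cite{LSS20}.
That sampling keeps a well-connected hypergraph connected is well known; see \cite{GKP17}.
The new ingredients are the choice of $\tau$ and the covering lemma (Lemma~\ref{lem:cover}).

\subsection*{Organization}

Section~\ref{sec:alg} presents the algorithm and proves Theorem~\ref{thm:penalty}, assuming the covering lemma.
Section~\ref{sec:cover} proves that lemma.
Section~\ref{sec:hard} proves Theorem~\ref{thm:hard}.

\subsection*{Discussion and future work}

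Our algorithm is randomized, and we have not tried to optimize its exponent.
Is there a deterministic algorithm, or one with exponent $O(k)$?
We do not settle $k$-partition for general submodular functions, because our contraction step needs explicit hyperedges.
Among nonconstant nondecreasing penalties, Theorems~\ref{thm:penalty} and~\ref{thm:hard} leave only those that increase strictly up to some $t<k$ and are constant afterwards.
The case $t=2$ is Hypergraph $k$-Cut, and we leave $3\le t<k$ open.

\section{Hypergraph $k$-partition in $n^{\poly(k)}$ time}\label{sec:alg}

We use optimality only through the following weak consequence, which does not mention the penalty.

\begin{definition}
Let $P$ be a $k$-partition.
Another $k$-partition $Q$ \emph{lowers} a hyperedge $e$ if $|e|_Q<|e|_P$, and \emph{raises} it if $|e|_Q>|e|_P$.
For an integer $\gamma\ge1$, we call $P$ \emph{$\gamma$-admissible} if every $k$-partition $Q$ satisfies
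\begin{equation}\label{eq:adm}
w(\text{hyperedges lowered by }Q)\le\gamma\cdot w(\text{hyperedges raised by }Q).
\end{equation}
\end{definition}

For $U\subseteq V$, let $G[U]$ be the hypergraph on $U$ that has a hyperedge $e\cap U$ of weight $w(e)$ for each $e$ meeting $U$.

\begin{lemma}[Admissibility]\label{lem:adm}
(a) If $g$ is strictly increasing, every minimizer of $\cost_g$ is $(g(k)-g(1))$-admissible.
(b) If $P$ is $\gamma$-admissible and $U$ is the union of $\ell$ of its parts, then those parts form a $\gamma$-admissible $\ell$-partition of $G[U]$.
\end{lemma}
\begin{proof}
For (a), lowering $e$ saves at least $w(e)$, and raising it costs at most $(g(k)-g(1))w(e)$.
For (b), extend an $\ell$-partition of $U$ by the parts of $P$ outside $U$.
The extension raises or lowers $e$ exactly when the $\ell$-partition raises or lowers $e\cap U$.
\end{proof}

Call $G$ \emph{padded} if every pair of vertices is a hyperedge.
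If $G$ is padded, so is $G[U]$.
Our main task is to show that in a padded hypergraph we can find a nontrivial union of parts with inverse-polynomial probability.
Recursion will do the rest.

From now on, fix $k\ge2$, a padded $G$, and a $\gamma$-admissible $k$-partition $P=(V_1,\dots,V_k)$.
Set
\[
r=9\gamma k^2,\qquad R=75\gamma^4k^4 .
\]
A part with fewer than $r$ vertices can be guessed outright.
The next definition and the two lemmas after it concern the remaining case, in which \emph{every part has at least $r$ vertices}.

\begin{definition}[The scale $\tau$]\label{def:scale}
For $i\ne j$, the \emph{$j$-cost} of a partition of $V_i$ is the weight of the hyperedges that miss $V_j$ and meet at least two of its classes.
Let $\tau_{ij}$ be the minimum $j$-cost of a partition of $V_i$ into $r$ nonempty classes.
Let $\tau$ be the least number for which the digraph on $[k]$ with arc set
\[
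D=\{(i,j):\tau_{ij}\le\tau\}
\]
is strongly connected.
\end{definition}

Since $G$ is padded, $\tau>0$.
The pairs with $\tau_{ij}<\tau$ do not form a strongly connected digraph.
So we may fix a set $I$ with $\emptyset\ne I\subsetneq[k]$ and
\begin{equation}\label{eq:I}
\tau_{ij}\ge\tau\qquad\text{for all } i\notin I,\ j\in I .
\end{equation}
Let $U=\bigcup_{i\notin I}V_i$. This is the union of parts that we will find.
The objects $\tau$, $D$ and $I$ appear only in the analysis.

The first lemma says that the boundary of any part can be covered from inside, up to weight $O(\tau)$.
We prove it in Section~\ref{sec:cover}.

\begin{lemma}[Covering the boundary of a part]\label{lem:cover}
There is a randomized polynomial-time procedure (Algorithm~\ref{alg:cover}), whose input is only $G$, $k$ and $\gamma$, with the following guarantee.
For each $j\in[k]$, with probability at least $(2n)^{-(4\gamma+1)k}$ it returns a set $C\subseteq V_j$ such that
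\begin{equation}\label{eq:cover}
w(\{e\in\delta(V_j): e\cap C=\emptyset\})\le R\tau .
\end{equation}
\end{lemma}

Given $C$, we run Karger's contraction process \cite{Kar93} on the hyperedges that miss it.

\begin{algorithm}[Contraction]\label{alg:contract}\mbox{}\\
\textbf{Input:} $G$, $k$, $\gamma$, and a set $C\subseteq V$.
\begin{enumerate}
\item Delete all hyperedges that meet $C$. Make each vertex a super-vertex.
\item Draw $b$ uniformly from $\{0,\dots,n-1\}$. Repeat the following $b$ times, or until it is impossible.
Among the hyperedges meeting at least two super-vertices, pick one with probability proportional to its weight, and merge the super-vertices it meets.
\item Draw $kr$ vertices independently and uniformly.
\end{enumerate}
\textbf{Output:} The union $S$ of the super-vertices containing the drawn vertices.
\end{algorithm}

The second lemma says that this can separate $U$ from $V_j$.
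We prove it in Section~\ref{sec:contract}.

\begin{lemma}[Contraction after covering]\label{lem:contract}
Let $j\in I$, and let $C\subseteq V_j$ satisfy \eqref{eq:cover}.
With probability at least $(2n)^{-2rR-kr-1}$, Algorithm~\ref{alg:contract} returns a set $S$ with $U\subseteq S\subseteq V\setminus V_j$.
\end{lemma}

The set $S$ may cut through other parts indexed by $I$.
Intersecting one such set for each $j\in I$ removes them all.

\begin{algorithm}[Splitting off a union of parts]\label{alg:split}\mbox{}\\
\textbf{Input:} A padded hypergraph $G$, and integers $k\ge2$ and $\gamma\ge1$.
\begin{enumerate}
\item With probability $1/2$, draw $r$ vertices independently and uniformly, return the set they form, and stop.
\item Otherwise, draw $h$ uniformly from $[k-1]$. For $t=1,\dots,h$, independently:
\begin{enumerate}
\item run Algorithm~\ref{alg:cover} to obtain a set $C_t$;
\item run Algorithm~\ref{alg:contract} on $C_t$ to obtain a set $S_t$.
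\end{enumerate}
\end{enumerate}
\textbf{Output:} $S_1\cap\dots\cap S_h$.
\end{algorithm}

\begin{proposition}\label{prop:split}
Let $P$ be any $\gamma$-admissible $k$-partition of a padded hypergraph.
With probability $n^{-O(\gamma^5k^7)}$, Algorithm~\ref{alg:split} returns a union of at least one and at most $k-1$ parts of $P$.
\end{proposition}
\begin{proof}
If some part has fewer than $r$ vertices, Step 1 returns it with probability at least $n^{-r}/2$.

Otherwise, write $I=\{j_1,\dots,j_{|I|}\}$.
With probability at least $1/(2k)$ we reach Step 2 and draw $h=|I|$.
By Lemmas~\ref{lem:cover} and~\ref{lem:contract}, iteration $t$ satisfies $U\subseteq S_t\subseteq V\setminus V_{j_t}$ with probability $n^{-O(\gamma^5k^6)}$.
If all $h<k$ iterations do so, the output is exactly $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:penalty}]
Multiply all weights by $\gamma n^2$, and add a hyperedge of weight $1$ on every pair of vertices.
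The cost of the new hyperedges varies by at most $\gamma\binom n2<\gamma n^2$ over all partitions.
So every optimum of the padded hypergraph is an optimum of the original one.
Fix such an optimum $P$. It is $\gamma$-admissible by Lemma~\ref{lem:adm}(a).

A \emph{trial} on $(G,k)$ returns the single part $V$ if $k=1$.
Otherwise it runs Algorithm~\ref{alg:split} to get a set $U'$, draws $\ell$ uniformly from $[k-1]$, and combines the results of trials on $(G[U'],\ell)$ and $(G[V\setminus U'],k-\ell)$.
It fails if either side has fewer vertices than its number of parts.

Suppose $U'$ is a union of exactly $\ell$ parts of $P$.
Then both recursive instances are padded, and $P$ induces a $\gamma$-admissible partition of each, by Lemma~\ref{lem:adm}(b).
A trial makes at most $k-1$ splits in total.
By Proposition~\ref{prop:split} and induction, it returns $P$ with probability $n^{-O(\gamma^5k^8)}$.
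Each trial takes time polynomial in $|G|$, $k$ and $\gamma$.
We run $n^{O(\gamma^5k^8)}$ trials and keep the cheapest partition.
\end{proof}

The same argument shows that a padded hypergraph has at most $n^{O(\gamma^5k^8)}$ $\gamma$-admissible $k$-partitions.
Without padding this is false: if $V$ itself is the only hyperedge, every $k$-partition is optimal.

\subsection{Contracting the remaining hyperedges}\label{sec:contract}

\begin{proof}[Proof of Lemma~\ref{lem:contract}]
Let $F$ be the set of hyperedges that miss $V_j$.
Since $C\subseteq V_j$, none of them is deleted.
Put $\lambda=\tau/r$.
Call a nonempty set $A$ a \emph{chunk} if, for every division of $A$ into two nonempty sets, the hyperedges of $F$ meeting both sets weigh at least $\lambda$.

\begin{claim}
For each $i\notin I$, the part $V_i$ is a disjoint union of fewer than $r$ chunks.
\end{claim}
\begin{proof}
Start with the single set $V_i$. While some current set is not a chunk, divide it in a way that witnesses this.
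After $r-1$ divisions we would have $r$ classes with $j$-cost less than $(r-1)\lambda<\tau$.
This contradicts \eqref{eq:I}.
\end{proof}

Give each undeleted hyperedge $e$ an independent exponential clock of rate $w(e)$, and contract $e$ when its clock rings.
By memorylessness, the successive merges have the same distribution as in Step 2 of Algorithm~\ref{alg:contract}.

\begin{claim}
At time $\theta$, a chunk $A$ lies in a single super-vertex with probability at least $1-|A|e^{-\lambda\theta/2}$.
The clocks of $F$ alone suffice for this.
\end{claim}
\begin{proof}
Let $N$ be the number of components into which $A$ is divided by the sets $e\cap A$, for those $e\in F$ whose clocks have rung.
Suppose $N\ge2$.
For each component, the hyperedges of $F$ meeting it and another component weigh at least $\lambda$.
A hyperedge meeting $c\ge2$ components reduces $N$ by $c-1\ge c/2$ when it rings.
So $N$ decreases at expected rate at least $\lambda N/2$.
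It follows that $\frac{d}{d\theta}\mathbb E[N-1]\le-\frac\lambda2\,\mathbb E[N-1]$.
Hence $\mathbb E[N-1]\le|A|e^{-\lambda\theta/2}$, and Markov's inequality finishes the proof.
\end{proof}

Take $\theta=2\ln(2n)/\lambda$.
The chunks of the parts $V_i$ with $i\notin I$ are disjoint.
So with probability at least $1/2$, the clocks of $F$ connect every one of them by time $\theta$.
By \eqref{eq:cover}, no undeleted hyperedge of $\delta(V_j)$ rings by time $\theta$ with probability at least
\[
e^{-\theta R\tau}=(2n)^{-2rR}.
\]
The two events are independent, because $F$ and $\delta(V_j)$ are disjoint.

Suppose both occur.
Then at time $\theta$, each chunk lies in one super-vertex, and each super-vertex is inside $V_j$ or disjoint from it.
With probability $1/n$, the number $b$ equals the number of merges up to time $\theta$.
There are fewer than $kr$ chunks.
So with probability at least $n^{-kr}$, Step 3 draws only vertices of $U$, and at least one from each chunk.
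In that case $U\subseteq S\subseteq V\setminus V_j$.
Multiplying these probabilities gives the lemma.
\end{proof}

\section{Covering the boundary of a part}\label{sec:cover}

We keep the setting of Definition~\ref{def:scale}.
For $i\ne j$, let $H_{ij}$ be the set of hyperedges meeting both $V_i$ and $V_j$.
For $A\subseteq V_i$, define
\[
\tie_j(A)=w(\{e : e \text{ meets } A \text{ and } V_i\setminus A,\text{ and misses }V_j\}).
\]
The basic observation is that a subset of $V_i$ with a small tie meets almost all of $H_{ij}$.

\begin{lemma}[Exchange]\label{lem:exchange}
For $i\ne j$ and nonempty $A\subseteq V_i$,
\[
w(\{e\in H_{ij}: e\cap A=\emptyset\})\le\gamma\,\tie_j(A).
\]
\end{lemma}
\begin{proof}
Obtain $Q$ from $P$ by replacing $V_i$ and $V_j$ with $A$ and $(V_i\cup V_j)\setminus A$.
Every hyperedge on the left-hand side is lowered.
A raised hyperedge meets both new parts but only one of the two old ones.
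So it meets $A$, misses $V_j$, and meets $V_i\setminus A$.
Now apply \eqref{eq:adm}.
\end{proof}

For each arc $(i,j)\in D$, fix a partition of $V_i$ into $r$ classes with $j$-cost at most $\tau$.
We call its classes the \emph{pieces} of the arc.
For such a piece $Z$, let
\[
\out(Z)=\delta(Z)\setminus H_{ij}.
\]
These are the hyperedges that leave $Z$ and miss $V_j$.
A hyperedge is \emph{loose at $i$} if it lies in $\delta(V_i)$ but in no $H_{il}$ with $(i,l)\in D$.
Set
\[
\Delta=5\gamma^2k^3\tau .
\]
The following structural lemma is where we use strong connectivity.
We prove it in Section~\ref{sec:structure}.

\begin{lemma}[Structure at scale $\tau$]\label{lem:structure}
(a) For each $i$, the hyperedges loose at $i$ weigh at most $\Delta$.
(b) Each arc of $D$ has at least $4\gamma$ pieces $Z$ with $w(\out(Z))\le\Delta$.
\end{lemma}

One piece from each arc leaving $i$ would therefore cover almost all of $\delta(V_i)$.
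But pieces may be large, so we cannot guess them vertex by vertex.
We will instead locate $H_{ij}$ approximately with one minimum cut, remove that cut, and look for a set with a small boundary in what remains.

We need two known algorithms.
First, given disjoint nonempty sets $S,T\subseteq V$, a set $X$ with $S\subseteq X\subseteq V\setminus T$ minimizing $w(\delta(X))$ can be found by one maximum-flow computation \cite{Law73}.
Second, call a nonempty $Y\subsetneq V$ \emph{extreme} if every nonempty proper subset of $Y$ has a strictly larger cut value than $Y$.
The extreme sets of a symmetric submodular function form a laminar family, so there are at most $2n$ of them, and they can be listed in polynomial time \cite{Nag10}.
This applies to the cut function of any hypergraph.
Every nonempty $Z\subsetneq V$ contains an extreme set of no larger cut value: among the nonempty subsets of $Z$ of least cut value, take an inclusion-minimal one.

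\begin{algorithm}[Covering]\label{alg:cover}\mbox{}\\
\textbf{Input:} $G$, $k$ and $\gamma$.
\begin{enumerate}
\item Set $C=\emptyset$.
\item Repeat $k-1$ times:
\begin{enumerate}
\item Draw $z_1,\dots,z_{4\gamma}\in V$ independently and uniformly. If two coincide, skip (b) and (c).
\item Find $X$ minimizing $w(\delta(X))$ subject to $z_1,\dots,z_{2\gamma}\in X$ and $z_{2\gamma+1},\dots,z_{4\gamma}\notin X$.
\item Let $G'$ be $G$ without the hyperedges of $\delta(X)$. Add the vertices of a uniformly random extreme set of $G'$ to $C$.
\end{enumerate}
\end{enumerate}
\textbf{Output:} The set $C$.
\end{algorithm}

To avoid a hyperedge of $H_{ij}$, the cut in Step (b) has to divide many pieces.
It saves that hyperedge only once, and pays separately inside each piece.
The next lemma makes this precise.

\begin{lemma}[A minimum cut approximates $H_{ij}$]\label{lem:mincut}
Let $Z_1,\dots,Z_{4\gamma}$ be distinct pieces of an arc $(i,j)$ with $w(\out(Z_t))\le\Delta$, and suppose $z_t\in Z_t$ for all $t$.
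Then the set $X$ in Step (b) satisfies
\[
w(H_{ij}\setminus\delta(X))\le6\gamma\Delta
\qquad\text{and}\qquad
w(\delta(X)\setminus H_{ij})\le8\gamma\Delta .
\]
\end{lemma}
\begin{proof}
Denote the two left-hand sides by $\mu$ and $\nu$.
The set $Z_1\cup\dots\cup Z_{2\gamma}$ is feasible in Step (b), and its cut value is at most $w(H_{ij})+2\gamma\Delta$.
Since $w(\delta(X))=w(H_{ij})-\mu+\nu$, we get
\begin{equation}\label{eq:upper}
\nu\le\mu+2\gamma\Delta .
\end{equation}

Write $\mu=\mu_0+\mu_1$, where $\mu_0$ counts the hyperedges of $H_{ij}$ that miss $X$, and $\mu_1$ counts those contained in $X$.
Fix $t\le2\gamma$, and let $A=Z_t\cap X$, which contains $z_t$.
Lemma~\ref{lem:exchange} gives $\tie_j(A)\ge\mu_0/\gamma$.
A hyperedge counted in $\tie_j(A)$ either belongs to $\out(Z_t)$, or is contained in $Z_t$ and belongs to $\delta(X)$.
So the hyperedges of $\delta(X)$ contained in $Z_t$ weigh at least $\mu_0/\gamma-\Delta$.
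For $t>2\gamma$, the same argument with $A=Z_t\setminus X$ gives the bound $\mu_1/\gamma-\Delta$.

These sets of hyperedges are disjoint for different $t$, and they are disjoint from $H_{ij}$.
Summing over $t$,
\begin{equation}\label{eq:lower}
\nu\ge2\mu-4\gamma\Delta .
\end{equation}
Together, \eqref{eq:upper} and \eqref{eq:lower} give $\mu\le6\gamma\Delta$ and $\nu\le8\gamma\Delta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
We prove the guarantee for the part $V_i$.
Fix an arc $(i,j)\in D$, and pieces $Z_1,\dots,Z_{4\gamma}$ as in Lemma~\ref{lem:structure}(b).
In one iteration, $z_t\in Z_t$ holds for all $t$ with probability at least $n^{-4\gamma}$.
Suppose it does.

By Lemma~\ref{lem:mincut}, the cut value of $Z_1$ in $G'$ is at most
\[
w(\out(Z_1))+w(H_{ij}\setminus\delta(X))\le7\gamma\Delta .
\]
So $G'$ has an extreme set $Y\subseteq Z_1$ with cut value at most $7\gamma\Delta$.
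Step (c) chooses it with probability at least $1/(2n)$.
The hyperedges counted in $\tie_j(Y)$ lie in $\delta(Y)\setminus H_{ij}$. Hence
\[
\tie_j(Y)\le w(\delta(Y)\setminus\delta(X))+w(\delta(X)\setminus H_{ij})\le15\gamma\Delta .
\]
By Lemma~\ref{lem:exchange}, the hyperedges of $H_{ij}$ that miss $Y$ weigh at most $15\gamma^2\Delta$.

At least one and at most $k-1$ arcs leave $i$.
Assign one of them to each iteration, so that every arc is used.
With probability at least $(2n)^{-(4\gamma+1)k}$, each iteration adds such a set $Y$ for its arc.
Then $C\subseteq V_i$.
A hyperedge of $\delta(V_i)$ is either loose at $i$ or in $H_{ij}$ for some arc $(i,j)$.
So by Lemma~\ref{lem:structure}(a), those that miss $C$ weigh at most
\[
\Delta+(k-1)\cdot15\gamma^2\Delta\le15\gamma^2k\Delta=R\tau. \qedhere
\]
\end{proof}

\subsection{The structure at scale $\tau$}\label{sec:structure}

\begin{proof}[Proof of Lemma~\ref{lem:structure}]
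For $l\ne i$ and $Z\subseteq V_i$, let
\[
p_l(Z)=w(\{e\in H_{il}: e\cap V_i\subseteq Z\}).
\]
For fixed $l$, disjoint sets $Z$ count disjoint sets of hyperedges.
We first compare the pieces of two arcs with the same tail.

\begin{claim}\label{claim:heavy}
Let $(i,j)$ and $(i,l)$ be distinct arcs of $D$.
At most $5\gamma$ pieces $Z$ of $(i,j)$ have $p_l(Z)>\gamma\tau$.
\end{claim}
\begin{proof}
Call these pieces heavy, and suppose there are $h\ge1$ of them.
Let $Z$ be a heavy piece minimizing $p=p_l(Z)$.
Let $Y$ be a piece of $(i,l)$ minimizing $q=p_j(Y)$.

We have $\tie_l(Y)\le\tau$.
By Lemma~\ref{lem:exchange}, the hyperedges of $H_{il}$ that miss $Y$ weigh at most $\gamma\tau<p$.
So some hyperedge counted in $p_l(Z)$ meets $Y$, and therefore $A=Z\cap Y$ is nonempty.

Consider a hyperedge $e$ counted in $\tie_l(A)$.
If it meets $V_i\setminus Y$, it meets two pieces of $(i,l)$ and misses $V_l$. Such hyperedges weigh at most $\tau$.
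Otherwise $e\cap V_i\subseteq Y$, and $e$ meets both $Z$ and $Y\setminus Z$, so it meets two pieces of $(i,j)$.
Those of this kind that miss $V_j$ weigh at most $\tau$, and those that meet $V_j$ are counted in $q$.
Thus $\tie_l(A)\le2\tau+q$.
Exchanging the roles of the two arcs gives $\tie_j(A)\le2\tau+p$.

For any piece $Z'\ne Z$ of $(i,j)$, the hyperedges counted in $p_l(Z')$ miss $A$.
The same holds for those counted in $p_j(Y')$, for any piece $Y'\ne Y$ of $(i,l)$.
Two applications of Lemma~\ref{lem:exchange} give
\[
(h-1)p\le\gamma(2\tau+q)\qquad\text{and}\qquad(r-1)q\le\gamma(2\tau+p).
\]
Since $r-1\ge\gamma$, the second inequality gives $q\le2\tau+p$.
Since $\tau<p$, the first then gives $(h-1)p\le\gamma(4\tau+p)<5\gamma p$.
So $h\le5\gamma$.
\end{proof}

Call a piece $Z$ of $(i,j)$ \emph{good} if $p_l(Z)\le\gamma\tau$ for every arc $(i,l)$ with $l\ne j$.
By Claim~\ref{claim:heavy}, every arc has at least $r-5\gamma k\ge4\gamma k^2$ good pieces.
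Let $L(Z)$ be the weight of the hyperedges $e$ that are loose at $i$ and satisfy $e\cap V_i\subseteq Z$.

\begin{claim}\label{claim:out}
Every good piece $Z$ satisfies $w(\out(Z))\le\gamma k\tau+L(Z)$.
\end{claim}
\begin{proof}
Let $Z$ be a piece of $(i,j)$, and let $e\in\out(Z)$.
If $e$ meets a second piece, it contributes to the $j$-cost of the partition into pieces, which is at most $\tau$.
Otherwise $e\cap V_i\subseteq Z$ and $e\in\delta(V_i)$.
Then either $e$ is loose at $i$, or it is counted in $p_l(Z)$ for one of the at most $k-2$ other arcs $(i,l)$.
\end{proof}

Let $W$ be the maximum over $i$ of the weight of the hyperedges loose at $i$, and put
\[
\eta=\gamma k\tau+\frac{W}{4\gamma k^2}.
\]
The values $L(Z)$ over the pieces of one arc sum to at most $W$.
So by Claim~\ref{claim:out}, every arc has a piece $Z$ with $w(\out(Z))\le\eta$.
We use these pieces to build a competitor to $P$.

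\begin{claim}\label{claim:tree}
For $c\ne i$, the hyperedges that are loose at $i$ and meet $V_c$ weigh at most $2\gamma k\eta$.
\end{claim}
\begin{proof}
Since $D$ is strongly connected, it contains a spanning tree directed towards $c$.
Write its arcs as $(a,\pi(a))$ for $a\ne c$.
For each one, choose a piece $Z_a\subseteq V_a$ with $w(\out(Z_a))\le\eta$.
Let $Q$ consist of the $k-1$ sets $Z_a$ and the rest of $V$.
The rest contains $V_c$, so $Q$ is a $k$-partition.
Let $B=\bigcup_a\out(Z_a)$, so that $w(B)\le k\eta$.

Consider $e\notin B$, and let $N$ be the set of indices of the parts of $P$ that $e$ meets.
If $e$ is contained in some $Z_a$, then $|e|_Q=|e|_P=1$.
Otherwise, whenever $e$ meets $Z_a$ it lies in $\delta(Z_a)\setminus\out(Z_a)$, and so $a,\pi(a)\in N$.
A tree has at most $|N|-1$ arcs with both ends in $N$.
Thus $e$ meets at most $|N|-1$ of the sets $Z_a$, and $|e|_Q\le|N|$.
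We conclude that $Q$ raises only hyperedges of $B$.

Now suppose also that $e$ is loose at $i$ and meets $V_c$.
Then $i,c\in N$, and $\pi(i)\notin N$.
So $e$ can meet $Z_a$ only for $a\in N\setminus\{i,c\}$.
This gives $|e|_Q\le|N|-1$, which means that $e$ is lowered.
By \eqref{eq:adm}, such hyperedges weigh at most $\gamma\,w(B)$.
Adding those in $B$ gives at most $(\gamma+1)k\eta\le2\gamma k\eta$.
\end{proof}

Every hyperedge loose at $i$ meets some $V_c$ with $c\ne i$.
Summing Claim~\ref{claim:tree} over $c$,
\[
W\le2\gamma k^2\eta=2\gamma^2k^3\tau+\frac W2 .
\]
Therefore $W\le4\gamma^2k^3\tau\le\Delta$, which proves (a).
By Claim~\ref{claim:out}, every good piece has $w(\out(Z))\le\gamma k\tau+W\le\Delta$.
Each arc has at least $4\gamma$ good pieces, which proves (b).
\end{proof}

\section{Penalties with a flat step}\label{sec:hard}

Our analysis needs every decrease in $|e|_P$ to save something.
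Without this, the problem can encode the \emph{No-Rainbow} problem.
Its input is a set $V_0$ with $|V_0|\ge3$ and a family of $m$ triples from $V_0$.
The question is whether $V_0$ has a $3$-coloring that uses all three colors and gives no triple three different colors.
Zhuk \cite{Zhu21} proved that this is NP-complete.

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Add a set $K$ of $k-3$ new vertices to $V_0$.
Since $a+2\le k$, we can fix $K_0\subseteq K$ with $|K_0|=a-1$.
For each triple $T$, create the hyperedge $T\cup K_0$ with weight $1$.
If $a\ge2$, then for each $K'\subseteq K$ of size $a-2$, also create a \emph{guard} $V_0\cup K'$ with weight $m(g(k)-g(1))+1$.
We show that the instance has a valid coloring exactly when some $k$-partition costs at most $g(a)\,w(E)$.

Given a valid coloring, take its three color classes and the singletons of $K$.
Each hyperedge meets $a$ or $a+1$ parts, so the cost is $g(a)\,w(E)$.

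Conversely, take a $k$-partition of cost at most $g(a)\,w(E)$, and let $c$ be the number of parts meeting $V_0$.
At most $k-3$ parts lie inside $K$, so $c\ge3$.
If $a=1$, no triple meets three parts.
Merging the $c$ classes of $V_0$ into three then gives a valid coloring.

Now let $a\ge2$.
A guard omits only $k-a-1$ vertices, so it meets at least $a+1$ parts and pays at least $g(a)$ per unit of weight.
If a guard met $a+2$ or more parts, its excess cost would exceed all possible savings on the $m$ other hyperedges.
So every guard meets exactly $a+1$ parts.

If $c\ge4$, choose $K'$ to meet as many as possible of the $k-c$ parts inside $K$.
Its guard meets at least $\min(c+a-2,k)\ge a+2$ parts, a contradiction.
Hence $c=3$, and the vertices of $K$ are singleton parts.
Each hyperedge $T\cup K_0$ now meets at least $a$ parts.
It costs more than $g(a)$ exactly when $T$ receives three colors, so the coloring of $V_0$ is valid.
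\end{proof}

\begin{thebibliography}{HLMSX23}

\bibitem[CC22]{CC22}
K.~Chandrasekaran and C.~Chekuri.
Hypergraph $k$-cut for fixed $k$ in deterministic polynomial time.
\emph{Mathematics of Operations Research}, 47, 2022.

\bibitem[CC23]{CC23}
K.~Chandrasekaran and C.~Chekuri.
Min-max partitioning of hypergraphs and symmetric submodular functions.
\emph{Combinatorica}, 43, 2023.

\bibitem[CXY21]{CXY21}
K.~Chandrasekaran, C.~Xu, and X.~Yu.
Hypergraph $k$-cut in randomized polynomial time.
\emph{Mathematical Programming}, 186, 2021.

\bibitem[DEFPR03]{DEFPR03}
R.~Downey, V.~Estivill-Castro, M.~Fellows, E.~Prieto, and F.~Rosamond.
Cutting up is hard to do: the parameterised complexity of $k$-cut and related problems.
\emph{Electronic Notes in Theoretical Computer Science}, 78, 2003.

\bibitem[FPZ19]{FPZ19}
K.~Fox, D.~Panigrahi, and F.~Zhang.
Minimum cut and minimum $k$-cut in hypergraphs via branching contractions.
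In \emph{SODA}, 2019.

\bibitem[GH94]{GH94}
O.~Goldschmidt and D.~Hochbaum.
A polynomial algorithm for the $k$-cut problem for fixed $k$.
\emph{Mathematics of Operations Research}, 19, 1994.

\bibitem[GHLL22]{GHLL22}
A.~Gupta, D.~Harris, E.~Lee, and J.~Li.
Optimal bounds for the $k$-cut problem.
\emph{Journal of the ACM}, 69, 2022.

\bibitem[GKP17]{GKP17}
M.~Ghaffari, D.~Karger, and D.~Panigrahi.
Random contractions and sampling for hypergraph and hedge connectivity.
In \emph{SODA}, 2017.

\bibitem[GQ12]{GQ12}
F.~Gui\~nez and M.~Queyranne.
The size-constrained submodular $k$-partition problem.
Manuscript, 2012.

\bibitem[HLMSX23]{HLMSX23}
T.~Hirayama, Y.~Liu, K.~Makino, K.~Shi, and C.~Xu.
A polynomial time algorithm for finding a minimum 4-partition of a submodular function.
In \emph{SODA}, 2023.

\bibitem[Kar93]{Kar93}
D.~Karger.
Global min-cuts in RNC, and other ramifications of a simple min-cut algorithm.
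In \emph{SODA}, 1993.

\bibitem[KS96]{KS96}
D.~Karger and C.~Stein.
A new approach to the minimum cut problem.
\emph{Journal of the ACM}, 43, 1996.

\bibitem[Law73]{Law73}
E.~Lawler.
Cutsets and partitions of hypergraphs.
\emph{Networks}, 3, 1973.

\bibitem[LSS20]{LSS20}
D.~Lokshtanov, S.~Saurabh, and V.~Surianarayanan.
A parameterized approximation scheme for Min $k$-Cut.
In \emph{FOCS}, 2020.

\bibitem[LV26]{LV26}
J.~Li and T.~Vaughn.
Faster minimum $k$-cut I: simple and sparse weighted graphs.
arXiv:2609.27781, 2026.

\bibitem[Nag10]{Nag10}
H.~Nagamochi.
Minimum degree orderings.
\emph{Algorithmica}, 56, 2010.

\bibitem[OFN12]{OFN12}
K.~Okumoto, T.~Fukunaga, and H.~Nagamochi.
Divide-and-conquer algorithms for partitioning hypergraphs and submodular systems.
\emph{Algorithmica}, 62, 2012.

\bibitem[RSW18]{RSW18}
A.~Rubinstein, T.~Schramm, and S.~M. Weinberg.
Computing exact minimum cuts without knowing the graph.
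In \emph{ITCS}, 2018.

\bibitem[Vau26]{Vau26}
T.~Vaughn.
Faster minimum $k$-cut II: improved randomized and deterministic algorithms for weighted graphs.
arXiv:2609.27797, 2026.

\bibitem[Zhu21]{Zhu21}
D.~Zhuk.
No-rainbow problem and the surjective constraint satisfaction problem.
In \emph{LICS}, 2021.

\bibitem[ZNI05]{ZNI05}
L.~Zhao, H.~Nagamochi, and T.~Ibaraki.
Greedy splitting algorithms for approximating multiway partition problems.
\emph{Mathematical Programming}, 102, 2005.

\end{thebibliography}
\end{document}
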